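\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,fullpage,parskip,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}

\title{Critical wellposedness of Chern-Simons-Schr\"odinger}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

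\begin{abstract}
We study the planar Chern-Simons-Schr\"odinger system at its critical regularity, with no symmetry assumption. In the Coulomb gauge we prove local wellposedness for all $L^2$ data, and global wellposedness and scattering for small $L^2$ data. Wellposedness also holds in $H^s$ for every $s\ge0$, in both the Coulomb gauge and the heat gauge. For $s<0$ the Coulomb flow is discontinuous. In the defocusing case we obtain global existence and scattering on an open dense subset of $L^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Chern-Simons-Schr\"odinger system of Jackiw and Pi \cite{JP} is a mean field model for charged nonrelativistic particles in the plane, each carrying a magnetic flux. Its unknowns are a complex field $\phi$ and a real one-form $A=(A_t,A_1,A_2)$ on $\R^{2+1}$. With $D_\alpha=\partial_\alpha+iA_\alpha$ and $J_\ell=\Im(\bar\phi D_\ell\phi)$, the equations are
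\begin{equation}\label{CSS}
\begin{cases}
D_t\phi=iD_\ell D_\ell\phi+ig|\phi|^2\phi,\\
\partial_tA_1-\partial_1A_t=-J_2,\\
\partial_tA_2-\partial_2A_t=J_1,\\
\partial_1A_2-\partial_2A_1=-\frac12|\phi|^2 .
\end{cases}
\end{equation}
The coupling constant $g\in\R$ is fixed throughout, and constants may depend on it. A repeated index $\ell$ is summed over $1,2$, and $A_x=(A_1,A_2)$.

The gauge transformations $(\phi,A)\mapsto(e^{-i\theta}\phi,A+d\theta)$ map solutions to solutions. Smooth solutions conserve
\[
M(\phi)=\int_{\R^2}|\phi|^2dx,\qquad E(\phi)=\frac12\int_{\R^2}|D_x\phi|^2-\frac g2|\phi|^4\,dx .
\]
The energy is coercive when $g<1$, which is called the defocusing case. The scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x)$ leaves $M$ unchanged, so the problem is $L^2$ critical.

Berg\'e, de Bouard and Saut \cite{BBS} proved local wellposedness in $H^2$ and gave conditions for blowup. Huh \cite{Huh} proved uniqueness in $H^1$, and Lim \cite{Lim} proved local wellposedness for large data in $H^s$, $s\ge1$. For global existence at that regularity see \cite{Lim,Ataei}. Below the energy space, Liu, Smith and Tataru \cite{LST} used the heat gauge to prove local wellposedness for data which are small in $H^s$, $s>0$. The theorems of \cite{Lim} and \cite{LST} appear to be the best ones known for general data; see also the recent account in \cite{Zhao}. Scattering was obtained by Oh and Pusateri \cite{OP} for small, smooth, localized data, and by Liu and Smith \cite{LS} for equivariant $L^2$ data.

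Global wellposedness for small $L^2$ data is named in \cite{LST} as the ideal result, out of reach there because of logarithmic divergences. In \cite{LS} it is posed as an open problem in any gauge. This article solves that problem, and also removes the smallness assumption from the local theory. The statements depend on the gauge, and are given in the next section.

\section{Gauge selection}

We work in the \emph{Coulomb gauge} $\nabla\cdot A_x=0$. The field equations then give
\begin{equation}\label{A}
A_\ell=a_\ell*|\phi|^2,\qquad A_t=-2a_\ell*J_\ell,\qquad a(x)=\frac{(x_2,-x_1)}{4\pi|x|^2}.
\end{equation}
We write $S=i\partial_t+\Delta$, where $\Delta$ always acts in all the spatial variables present. The problem becomes
\begin{equation}\label{NLS}
S\phi=N(\phi):=-2iA_\ell\partial_\ell\phi+A_t\phi+|A_x|^2\phi-g|\phi|^2\phi,\qquad\phi(0)=\phi_0 .
\end{equation}
A \emph{smooth solution} is one in $C(I;H^\infty)$. A smooth solution of \eqref{NLS} solves all of \eqref{CSS}. Indeed $\partial_t|\phi|^2=-2\partial_\ell J_\ell$, so the errors in the second and third equations form an $L^4$ vector field with zero divergence and curl.

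The \emph{heat gauge} of \cite{LST} requires $A_t=\nabla\cdot A_x$ for $t\ge0$, with both sides zero at $t=0$. A smooth Coulomb solution is brought into this gauge by the transformation with
\begin{equation}\label{theta}
\theta(t)=-\int_0^te^{(t-t')\Delta}A_t(t')\,dt'.
\end{equation}

For each closed interval $I$ we define in \S\ref{s:fs} a Banach space $X(I)$. It embeds in $C_b(I;L^2)$ and in the Strichartz spaces, and $N(\phi)$ is a well-defined distribution for $\phi\in X(I)$. Let $P_{>\lambda}$ be the sharp Fourier cutoff to $|\xi|>\lambda$. We can now state the main theorem.

\begin{thm}\label{t:main}
a) Small data. There is $\eps_0>0$ such that for every $\phi_0$ in $\cU=\{\|\phi_0\|_{L^2}<\eps_0\}$ the problem \eqref{NLS} has a solution $\phi\in X(I)$ with $I=\R$. This solution scatters: $e^{-it\Delta}\phi(t)$ converges in $L^2$ as $t\to\pm\infty$.

b) Large data. For each $m\ge1$ there are $\eps,T>0$ such that, for every $\lambda>0$ and every $\phi_0$ in
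\[
\cU=\{\|\phi_0\|_{L^2}<m,\ \|P_{>\lambda}\phi_0\|_{L^2}<\eps\},
\]
the problem \eqref{NLS} has a solution $\phi\in X(I)$ with $I=[-T\lambda^{-2},T\lambda^{-2}]$.

c) Uniqueness and dependence. Solutions in $X$ are unique and conserve $M$. In both a) and b) the map $\phi_0\mapsto\phi$ is real analytic from $\cU$ to $X(I)$. For every $s\ge0$ it is locally Lipschitz from $\cU\cap H^s$ to $C_b(I;H^s)$.
\end{thm}

Part b) covers every $L^2$ function, for suitable $m$ and $\lambda$. For $s>0$ it gives a lifespan of at least $c(m,s)\|\phi_0\|_{H^s}^{-2/s}$. By c), the flow is the unique continuous extension of the flow on smooth data.

The same holds in the gauge of \cite{LST}. Thus their existence and Lipschitz statements extend to $s=0$, to large data, and, for small charge, to all positive times.

\begin{thm}\label{t:heat}
Let $\cU$ and $I$ be as in a) or b) above, and let $I_+=I\cap[0,\infty)$. The heat gauge solution map $\phi_0\mapsto e^{-i\theta}\phi$ extends from $\cU\cap H^\infty$ to a real analytic map $\cU\to C_b(I_+;L^2)$. For every $s\ge0$ it is locally Lipschitz from $\cU\cap H^s$ to $C_b(I_+;H^s)$.
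\end{thm}

The range of $s$ in Theorem \ref{t:main} cannot be enlarged.

\begin{thm}\label{t:ill}
There are Schwartz data $\phi_0^n,\phi_0$, with $L^2$ norms as small as we wish, such that $\phi_0^n\to\phi_0$ in $H^s$ for all $s<0$, while for each $t\in(0,1]$ the solutions $\phi^n(t)$ of \eqref{NLS} fail to converge to $\phi(t)$ in distributions.
\end{thm}

\begin{thm}\label{t:dense}
Let $g<1$. There is an open dense subset of $L^2$, containing the Schwartz class, on which the solutions of \eqref{NLS} are global and scatter as $t\to\pm\infty$.
\end{thm}

One expects Theorem \ref{t:dense} to hold on all of $L^2$, as it does for equivariant data \cite{LS}. We do not prove this.

The proof avoids the logarithmic losses by using no dyadic decomposition. We regard the derivative cubic term as a two-body interaction, and control it by difference quotients across hyperplanes in $\R^4$. The function spaces are defined by testing against two-body waves. All multilinear bounds then follow from Strichartz estimates and one resolvent estimate for a pair of transversal hyperplanes.

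Several ideas come from earlier work. The two-body interaction is the Aharonov-Bohm term of the anyon Hamiltonian, see \cite{JP}, and the cancellation between $A_\ell\partial_\ell\phi$ and $A_t\phi$ is the cubic null structure of \cite{OP}. Angular smoothing, as in \cite{Hoshiro}, is used in \cite{LST} for the potential generated by the data. Tensor products yield bilinear estimates in \cite{CGT,PV}. Resolvent bounds linking two different pairs of particles are the basis of the many-body version \cite{IO} of Kato's smoothing theory \cite{Kato}. Hadama \cite{Hadama} recently overcame a related time ordering difficulty in one dimension, by a Dyson series.

\section{Reductions using the Coulomb gauge}

We have $J_\ell=\Im(\bar\phi\partial_\ell\phi)+A_\ell|\phi|^2$, and $a_\ell*\partial_\ell|\phi|^2=0$ since $a$ is divergence free. Hence
\begin{equation}\label{split}
N(\phi)=N_3(\phi,\phi,\phi)+N_5(\phi)-g|\phi|^2\phi,
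\end{equation}
where
\begin{align}
N_3(u_1,u_2,u_3)&=-2i\big(a_\ell*(\bar u_3u_2)\big)\partial_\ell u_1+2i\big(a_\ell*(\bar u_3\partial_\ell u_2)\big)u_1,\label{N3}\\
N_5(\phi)&=|A_x|^2\phi-2\big(a_\ell*(A_\ell|\phi|^2)\big)\phi .\notag
\end{align}
Only $N_3$ is difficult. With $(u\otimes v)(x,y)=u(x)v(y)$ we have
\begin{equation}\label{form}
\la N_3(u_1,u_2,u_3),\psi\ra=\fq(u_1\otimes u_2,\psi\otimes u_3),\qquad
\fq(\Psi,\Phi)=-2i\int_{\R^4}\bar\Phi\;a(x-y)\cdot(\nabla_x-\nabla_y)\Psi .
\end{equation}
Put $(x-y)/\sqrt2=r(\cos\vartheta,\sin\vartheta)$ and $Z=(x+y)/\sqrt2$. The operator in $\fq$ is then $\frac{i}{2\pi r^2}\partial_\vartheta$. Expanding $\Psi=\sum_k\Psi_k(r,Z)e^{ik\vartheta}$ gives
\begin{equation}\label{series}
\fq(\Psi,\Phi)=-\sum_{k\in\Z}k\iint\Psi_k\bar\Phi_k\,\frac{dr}r\,dZ .
\end{equation}

For a hyperplane $\Pi=\{X\cdot\nu=c\}\subset\R^d$ with $|\nu|=1$, let $\sigma_\Pi$ be the reflection in $\Pi$ and set
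\[
K_\Pi\Psi(X)=\frac{\Psi(X)-\Psi(\sigma_\Pi X)}{X\cdot\nu-c}.
\]
These are the divided differences that occur in Dunkl operators \cite{Dunkl}. Hardy's inequality for odd functions of one variable gives
\begin{equation}\label{hardy}
\|K_\Pi\Psi\|_{L^2}\le4\|\nabla\Psi\|_{L^2},
\end{equation}
so $K_\Pi^*$ maps $L^2$ to $H^{-1}$. For $\e\in\Sp^1$ we use two families:
\[
K_{\e,c}\ \text{ for }\ \Pi=\{x\cdot\e=c\},\qquad K_\e\ \text{ for }\ \Pi=\{(x-y)\cdot\e=0\}.
\]

\begin{lem}\label{l:fejer}
If $u=\sum_ku_k(r)e^{ik\vartheta}\in L^2(\R^2)$, then
\[
\int_{\Sp^1}\|K_{\e,0}u\|_{L^2}^2\,d\e=16\pi^2\sum_k|k|\int_0^\infty|u_k(r)|^2\,\frac{dr}r .
\]
\end{lem}

\begin{proof}
Write $\e=(-\sin\alpha,\cos\alpha)$ and $\vartheta=\alpha+\beta$. The left side equals
\[
\int_0^\infty\int_0^{2\pi}\int_0^{2\pi}\frac{|u(r,\alpha+\beta)-u(r,\alpha-\beta)|^2}{\sin^2\beta}\,d\alpha\,d\beta\,\frac{dr}r .
\]
By Parseval, the integral of the numerator in $\alpha$ is $8\pi\sum|u_k|^2\sin^2k\beta$. It remains to use Fej\'er's identity $\int_0^{2\pi}\sin^2k\beta/\sin^2\beta\,d\beta=2\pi|k|$.
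\end{proof}

Let $\bK\Psi=(K_\e\Psi)_{\e\in\Sp^1}$. Its $L^2$ norms always include integration in $\e$. The lemma and \eqref{series} give
\begin{equation}\label{qbound}
|\fq(\Psi,\Phi)|\ls\|\bK\Psi\|_{L^2}\|\bK\Phi\|_{L^2}.
\end{equation}
Whenever the right side is finite, we take \eqref{series} as the definition of $\fq$.

\section{Function spaces}\label{s:fs}

\subsection{Smoothing across hyperplanes}
The spaces are built on the following estimate, whose proof is deferred to \S\ref{s:linear}.

\begin{prop}\label{p:smooth}
Let $\Pi,\Pi'\subset\R^d$ be hyperplanes with unit normals $\nu,\nu'$. Let $S\Phi=K_{\Pi'}^*F$, where $F\in L^2(\R^{1+d})$ and $\Phi(t_0)\in L^2$.

a) Energy bound: $\Phi\in C(\R;L^2)$ and $\|\Phi\|_{L^\infty L^2}\ls\|\Phi(t_0)\|_{L^2}+\|F\|_{L^2}$.

b) Transversal smoothing: if $|\nu\cdot\nu'|\le\frac34$, then $\|K_\Pi\Phi\|_{L^2(\R^{1+d})}\ls\|\Phi(t_0)\|_{L^2}+\|F\|_{L^2}$.

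The constants are absolute. The same bounds hold for functions with values in a separable Hilbert space.
\end{prop}

\subsection{The main function spaces}
Fix a separable infinite dimensional Hilbert space $\fh$.

\begin{defin}
A \emph{test wave} is a function $\Phi\in C(\R;L^2(\R^2_x\times\R^2_y;\fh))$ such that
\[
S\Phi=K^*F,\qquad\|\Phi\|_{L^\infty L^2}+\|F\|_{L^2}\le1,
\]
for some $F$ and some operator $K$ of the form $K_\e$ or $K_{\e,c}$. The space $Y(I)$ is the completion of $L^1(I;L^2(\R^2))$ in the norm
\[
\|G\|_Y=\sup_\Phi\int_I\Big\|\int_{\R^2}\overline{G(t,x)}\,\Phi(t,x,y)\,dx\Big\|_{L^2_y(\fh)}dt,
\]
where $\Phi$ runs over all test waves. Let $X_\infty(I)$ consist of those $u\in C(I;H^\infty)$ with $Su\in L^1(I;H^k)$ for all $k$. The space $X(I)$ is its completion in the norm
\[
\|u\|_X=\|u\|_{L^\infty L^2}+\|Su\|_Y .
\]
\end{defin}

Clearly $\|G\|_Y\le\|G\|_{L^1L^2}$. The $Y$ norm is monotone and subadditive in $I$. By density, $\|G\|_{Y(I')}\to0$ when $G\in Y(I)$ and $I'$ shrinks to a point. The $X$ norm is invariant under translations and under the scaling of the equation.

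By Proposition \ref{p:smooth}a), it is enough to use \emph{smooth} test waves. By this we mean that $\Phi(0)\in H^\infty$, and that $F\in C_c^\infty$ vanishes near the hyperplane. Then $K^*F\in C_c^\infty$ and $\Phi\in C^1(\R;H^\infty)$.

\begin{prop}\label{p:X}
The following hold uniformly in $I$ and $t_0\in I$.

a) Solvability: $u\mapsto(u(t_0),Su)$ is an isomorphism from $X$ onto $L^2\times Y$.

b) Strichartz bounds: $\|u\|_{L^qL^r}\ls_q\|u\|_X$ if $\frac1q+\frac1r=\frac12$ and $q>2$.

c) Embedding: $X$ injects into $C_b(I;L^2)$, and $Y$ into distributions. If $u\in X(\R)$, then $e^{-it\Delta}u(t)$ has $L^2$ limits as $t\to\pm\infty$.
\end{prop}

\begin{proof}
Let $u\in X_\infty$, and let $d_j$ be the increments of $e^{-it\Delta}u(t)$ over finitely many nonoverlapping intervals $I_j\subset I$. Take $\gamma\in L^2(\R^2)$ of norm one and identify $\fh$ with $\ell^2$. The free wave $(e^{it\Delta}d_j\otimes e^{it\Delta}\gamma)_j$ is $(\sum\|d_j\|^2)^{1/2}$ times a test wave. Therefore
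\[
\sum_j\|d_j\|_{L^2}^2\le\sum_j\int_{I_j}|\la Su,e^{it\Delta}d_j\ra|\,dt\le\|Su\|_Y\Big(\sum_j\|d_j\|_{L^2}^2\Big)^{1/2}.
\]
So the $2$-variation of $e^{-it\Delta}u(t)$ is at most $\|Su\|_Y$. This gives a) and the limits in c). For b) we use the known fact that, for continuous $u$, these Strichartz norms are bounded by $\|u\|_{L^\infty L^2}$ plus that $2$-variation. This is the chain $V^2_\Delta\subset U^q_\Delta\subset L^qL^r$; see \cite[\S2]{HHK}.

For injectivity, note that $\|G\|_Y=\sup_\psi|\int\la G,\psi\ra dt|$ for $G\in L^1L^2$. Here $\psi(t,x)=\la\Phi(t,x,\cdot),h(t)\ra$, where $\Phi$ is a smooth test wave and $h$ is a $C^1$ function with values in the unit ball of $L^2_y(\fh)$, compactly supported in the interior of $I$. Suppose that $u_n\in X_\infty$ is Cauchy in $X$ and tends to zero in $L^\infty L^2$. Then $\int\la Su_n,\psi\ra=\int\la u_n,S\psi\ra\to0$ for each such $\psi$. Hence $\|Su_n\|_Y\le\limsup_{l}\|S(u_n-u_l)\|_Y$, which tends to zero. The claim for $Y$ now follows from a).
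\end{proof}

\subsection{Linear estimates}\label{s:linear}
Here we prove Proposition \ref{p:smooth}. In one dimension $K_{\{0\}}$ maps $e^{ikh}$ to $2i\mu(k)$, where
\[
\mu(k)=\frac{\sin kh}{h}\in\mathfrak m:=L^2(\R_h).
\]
We have
\begin{equation}\label{mu}
\|\mu(k)\|_{\mathfrak m}^2=\pi|k|,\qquad\|\mu(k)-\mu(k')\|_{\mathfrak m}^2\le2\pi|k-k'|,
\end{equation}
the second bound because $|\sin kh-\sin k'h|\le2|\sin\frac{(k-k')h}2|$.

\begin{lem}\label{l:res}
If $|\nu\cdot\nu'|\le\frac34$, then $\|K_\Pi(-\Delta-\zeta)^{-1}K_{\Pi'}^*\|_{L^2\to L^2}\ls1$ for all nonreal $\zeta$.
\end{lem}

\begin{proof}
{\bf Step 1: Reductions.} After a translation both hyperplanes contain the origin. A Fourier transform in the directions orthogonal to $\nu$ and $\nu'$ only shifts $\zeta$ by a real number, so we may take $d=2$. If $\Re\zeta\le0$, then $||\xi|^2-\zeta|\ge|\xi|^2$ and \eqref{hardy} suffices. Otherwise we scale to $\zeta=1+i\eta$ with $\eta\ne0$.

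Frequencies outside a fixed neighborhood of the unit circle are again handled by \eqref{hardy}. By a finite partition of unity we may therefore insert a smooth multiplier $\chi(\xi)$, supported in a disc of radius $1/100$ centered on that circle. We use two systems of orthonormal coordinates,
\[
(p,k)=(\xi\cdot\nu^\perp,\xi\cdot\nu),\qquad(p',k')=(\xi\cdot\nu'^\perp,\xi\cdot\nu').
\]
On the circle $k^2+k'^2\ge1-|\nu\cdot\nu'|\ge\frac14$. Passing to the adjoint and reversing $\nu$ if necessary, we may assume that $k\ge\frac13$ at the center of the disc.

The number $\beta=\nu\cdot\nu'^\perp$ satisfies $\frac12\le|\beta|\le1$, and $dp\,dp'=|\beta|\,d\xi$. Take Fourier transforms along $\Pi$ and $\Pi'$. Up to a bounded factor, our operator becomes the integral operator on $L^2(\R;\mathfrak m)$ with kernel
\[
\cT(p,p')=\frac{n(\xi)}{|\xi|^2-1-i\eta},\qquad n(\xi)=\chi(\xi)\,\la\,\cdot\,,\mu(k')\ra\,\mu(k).
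\]
By \eqref{mu}, the operator valued function $n$ is bounded and H\"older continuous of order $\frac12$, and $\|n(\xi)\|^2\ls|k'|$.

{\bf Step 2: Freezing the kernel on the circle.} Let $\Lambda$ be the projection of the disc to the $p$ axis. For $p\in\Lambda$ set
\[
\kappa=\sqrt{1-p^2}\ge\tfrac14,\qquad\xi_*=p\nu^\perp+\kappa\nu,\qquad b(p)=\xi_*\cdot\nu'^\perp .
\]
Then $\xi-\xi_*=(k-\kappa)\nu$ and $p'-b(p)=\beta(k-\kappa)$. Since $dp$ is dominated by arclength on the circle, every $H\ge0$ satisfies
\begin{equation}\label{push}
\int_\Lambda H(b(p))\,dp\le2\int_{-1}^1\frac{H(b)}{\sqrt{1-b^2}}\,db .
\end{equation}
For $p\in\Lambda$ and $p'\in\R$ we compare $\cT$ with
\[
\cT_0(p,p')=\frac{n(\xi_*)}{2\kappa(k-\kappa)-i\eta}=\frac\beta{2\kappa}\,\frac{n(\xi_*)}{p'-b(p)-i\eta\beta/(2\kappa)} .
\]
Let $F^*(b)=\sup_{y\ne0}\|\int F(p')(p'-b-iy)^{-1}dp'\|_{\mathfrak m}$. The Cauchy integral is a linear combination of the Poisson integrals of $F$ and of its Hilbert transform. The maximal theorem therefore gives $\|F^*\|_{L^2}\ls\|F\|_{L^2}$. Moreover $\|n(\xi_*)\|^2\ls\sqrt{1-b(p)^2}$. So \eqref{push} yields
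\[
\|\cT_0F\|_{L^2}^2\ls\int_\Lambda\sqrt{1-b(p)^2}\;F^*(b(p))^2\,dp\ls\|F\|_{L^2}^2 .
\]

{\bf Step 3: The error.} The denominators of $\cT$ and $\cT_0$ differ by $(k-\kappa)^2$. The second has modulus $\gtrsim|k-\kappa|$. So does the first on the support of $\chi$, as $|\xi|^2-1=(k+\kappa)(k-\kappa)$. Also $\|n(\xi)-n(\xi_*)\|\ls\min(1,|k-\kappa|^{1/2})$. Consequently
\[
\|\cT(p,p')-\cT_0(p,p')\|\ls\omega(p'-b(p)),\qquad\omega(s)=\min(|s|^{-1/2},|s|^{-1}).
\]
Put $H=\omega*\|F(\cdot)\|_{\mathfrak m}$. Since $\omega\in L^{3/2}$, Young's inequality gives $\|H\|_{L^6}\ls\|F\|_{L^2}$. Since $(1-b^2)^{-1/2}\in L^{3/2}(-1,1)$, we conclude from \eqref{push} and H\"older's inequality that
\[
\|(\cT-\cT_0)F\|_{L^2}^2\ls\int_{-1}^1\frac{H(b)^2}{\sqrt{1-b^2}}\,db\ls\|F\|_{L^2}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
We first claim that
\begin{equation}\label{hom}
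\|K_\Pi e^{it\Delta}u\|_{L^2(\R^{1+d})}\ls\|u\|_{L^2}.
\end{equation}
The flow in the tangential variables is unitary and commutes with $K_\Pi$, so take $d=1$ and $\Pi=\{0\}$. Then $K_\Pi e^{it\Delta}u$ is a multiple of $\int e^{-itk^2}\mu(k)\hat u(k)\,dk$. On each half line substitute $\tau=k^2$ and use Plancherel in $t$. The squared norm is at most $C\int|k|^{-1}\|\mu(k)\|^2|\hat u|^2dk$, and \eqref{mu} gives \eqref{hom}. Part a) follows from the dual of \eqref{hom}.

By a) and \eqref{hom}, it suffices to prove b) when $F\in C_c^\infty$ vanishes near $\Pi'$ and $\Phi=0$ for large negative $t$. The general case follows by approximation and Fatou's lemma. For $\eta>0$, the time Fourier transform of $e^{-\eta t}\Phi$ is obtained from that of $e^{-\eta t}F$ by applying $-(-\Delta+\tau-i\eta)^{-1}K_{\Pi'}^*$. Lemma \ref{l:res} gives $\|e^{-\eta t}K_\Pi\Phi\|_{L^2}\ls\|e^{-\eta t}F\|_{L^2}$, and we let $\eta\to0$. The vector valued bounds follow by summing squares over an orthonormal basis.
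\end{proof}

\section{Bilinear estimates}

In the next lemma all norms on the left include integration over $t\in I$.

\begin{lem}\label{l:bil}
For $u,v\in X(I)$, $\e\in\Sp^1$, $c\in\R$ and every test wave $\Phi$,
\begin{align}
\|K_{\e,c}u\|_{L^2}&\ls\|u\|_X,\label{b1}\\
\|K_\e(u\otimes v)\|_{L^2}&\ls\|u\|_X\|v\|_X,\label{b2}\\
\big\|K_\e\big(\Phi(t,x,z)u(t,y)\big)\big\|_{L^2(I\times\R^6;\fh)}&\ls\|u\|_X.\label{b3}
\end{align}
In \eqref{b3} the operator $K_\e$ acts in the variables $(x,y)$.
\end{lem}

\begin{proof}
By approximation and Fatou's lemma we may assume that $I=[t_0,t_1]$, that $u,v\in X_\infty$, and that $\Phi$ is smooth. Each left side has the form $\|K\Psi\|_{L^2}$. Let $G\in C_c^\infty$ be supported in $t\in I$ and away from the hyperplane of $K$, with $\|G\|_{L^2}=1$. Solve
\[
S\Xi=K^*G,\qquad\Xi(t_1)=0.
\]
Then $\|\Xi\|_{L^\infty L^2}\ls1$ by Proposition \ref{p:smooth}a), and integration by parts gives
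\[
\Big|\int_I\la K\Psi,G\ra\,dt\Big|\ls\|\Psi(t_0)\|_{L^2}+\Big|\int_I\la S\Psi,\Xi\ra\,dt\Big| .
\]
The first term on the right is acceptable. We estimate the second in each case.

{\bf Case 1: $\Psi=u$.} If $\gamma\in L^2(\R^2;\fh)$ has norm one, then $\Xi\otimes e^{it\Delta}\gamma$ is a bounded multiple of a test wave. So the integral is $O(\|Su\|_Y)$.

{\bf Case 2: $\Psi=u\otimes v$.} Here $S\Psi=Su\otimes v+u\otimes Sv$. Both $\Xi(t,x,y)$ and $\Xi(t,y,x)$ are bounded multiples of test waves. So the integral is bounded by a constant times
\[
\|Su\|_Y\|v\|_{L^\infty L^2}+\|u\|_{L^\infty L^2}\|Sv\|_Y .
\]

{\bf Case 3: $\Psi=\Phi(x,z)u(y)$.} Write $S\Phi=K'^*F$, where $K'$ acts in $(x,z)$. Then
\[
\int_I\la S\Psi,\Xi\ra\,dt=\int_I\la F(x,z)u(y),K'\Xi\ra\,dt+\int_I\la\Phi(x,z)\,Su(y),\Xi\ra\,dt .
\]
In $\R^6$ the hyperplane of $K_\e$ has normal $\nu=(\e,-\e,0)/\sqrt2$. That of $K'$ has normal $\nu'=(\e',0,-\e')/\sqrt2$ or $(\e',0,0)$. Thus $|\nu\cdot\nu'|\le1/\sqrt2<\frac34$, whatever the directions $\e$ and $\e'$. Proposition \ref{p:smooth}b) gives $\|K'\Xi\|_{L^2}\ls1$, so the first integral is $O(\|u\|_{L^\infty L^2})$.

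Since $\|\Phi\|_{L^\infty L^2}\le1$, the second integral is at most
\[
\int_I\Big\|\int\overline{Su(t,y)}\,\Xi(t,x,y,z)\,dy\Big\|_{L^2_{x,z}(\fh)}dt .
\]
This quantity is unchanged if we replace $\Xi$ by $e^{-it\Delta_z}\Xi$. View the latter as a function of $(t,y,x)$ with values in $L^2_z(\fh)\cong\fh$. It solves the two-body equation with source $K_\e^*e^{-it\Delta_z}G$, so it is a bounded multiple of a test wave. Hence the second integral is $O(\|Su\|_Y)$.
\end{proof}

\section{Cubic and quintic terms}

\begin{prop}\label{p:cubic}
The map $N_3$ extends continuously from $X_\infty^3$ to $X^3$, and
\begin{equation}\label{tri}
\|N_3(u_1,u_2,u_3)\|_Y\ls\|\bK(u_1\otimes u_2)\|_{L^2}\|u_3\|_X\ls\|u_1\|_X\|u_2\|_X\|u_3\|_X .
\end{equation}
\end{prop}

\begin{proof}
Let $I$ be compact and $u_j\in X_\infty$, so that $N_3\in L^1L^2$. Let $\Phi(t,x,z)$ be a smooth test wave. Apply \eqref{form} and \eqref{qbound} to each component of $\Phi$ in an orthonormal basis of $L^2_z(\fh)$. At each time this gives
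\[
\Big\|\int\overline{N_3(u_1,u_2,u_3)}\;\Phi(x,z)\,dx\Big\|_{L^2_z(\fh)}\ls\|\bK(u_1\otimes u_2)\|_{L^2}\,\big\|\bK\big(\Phi(x,z)u_3(y)\big)\big\|_{L^2}.
\]
Integrate in $t$ and use Cauchy-Schwarz, \eqref{b3} and \eqref{b2}. If $I$ is unbounded, the first bound in \eqref{tri} shows that the truncations of $N_3$ to $|t|\le R$ converge in $Y$ as $R\to\infty$.
\end{proof}

The other terms in \eqref{split} lie in $L^1L^2$. By the Hardy-Littlewood-Sobolev inequality, convolution with $a$ maps $L^{5/3}$ to $L^{10}$ and $L^{10/7}$ to $L^5$. With H\"older's inequality we get
\begin{equation}\label{easy}
\|N_5(u)\|_{L^1L^2}\ls\|u\|_{L^5L^{10/3}}^5,\qquad\||u|^2u\|_{L^1L^2}\le\|u\|_{L^3L^6}^3,
\end{equation}
and likewise with distinct factors. Both norms are controlled by Proposition \ref{p:X}b).

Thus $N:X(I)\to Y(I)$ is a real polynomial map with terms of degree three and five, bounded uniformly in $I$. This gives the meaning of \eqref{NLS} for $\phi\in X$. By \eqref{qbound} and \eqref{b2}, the time integral of \eqref{form} remains valid for $u_j\in X$ and $\psi\in C_c^\infty$. In particular, $N(\phi)$ has its classical meaning whenever $\phi\in X\cap C(I;H^\infty)$.

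\section{The linear part of $N(f+w)$}

For large data a short time interval does not make $N_3$ perturbative, because a fast wave acquires a large phase in an arbitrarily short time. As in \cite{Lim}, we move a magnetic term to the left side of the equation.

Fix $m\ge1$ and $f\in L^2$ with $\|f\|_{L^2}\le m$ and $\hat f$ supported in the unit disc. We regard $f$ as constant in time on an interval $I\ni0$ with $|I|\le1$, so $\|f\|_X\le2m$. Set
\[
Lw=N_3(w,f,f)=-2iA^f\cdot\nabla w+Ww,\qquad A^f=a*|f|^2,\quad W=-2a_\ell*\Im(\bar f\partial_\ell f).
\]
The coefficients $A^f$ and $W$ are real, and $\nabla\cdot A^f=0$. By Bernstein's inequality, they and all their derivatives are bounded in terms of $m$.

\begin{prop}\label{p:L}
There is $T_1(m)>0$ such that for $|I|\le T_1(m)$ the map $w\mapsto(w(0),(S-L)w)$ is an isomorphism from $X$ onto $L^2\times Y$, with
\begin{equation}\label{Lest}
\|w\|_X\ls_m\|w(0)\|_{L^2}+\|(S-L)w\|_Y .
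\end{equation}
\end{prop}

We use the space-time seminorms $[w]_\e=\|K_\e(w\otimes f)\|_{L^2}$ and $[w]=\|\bK(w\otimes f)\|_{L^2}$. By \eqref{b2}, \eqref{tri} and \eqref{qbound},
\begin{equation}\label{semi}
[w]_\e\ls m\|w\|_X,\qquad\|Lw\|_Y\ls m[w],\qquad\int_I|\la Lw,v\ra|\,dt\ls[w][v],
\end{equation}
with absolute constants.

\begin{lem}\label{l:semi}
Let $w\in C(I;H^\infty)$.

a) If $p(\xi)$ is a symbol of order zero and $b(x)\in W^{1,\infty}$, then
\[
[p(D)w]_\e+[bw]_\e\le C\big([w]_\e+\|w\|_{L^2_{t,x}}\big),
\]
where $C$ depends only on $m$, $p$ and $\|b\|_{W^{1,\infty}}$.

b) Let $\varrho(r)=\int|f(r\e+s\e^\perp)|^2ds$. If $\xi\cdot\e$ has a fixed sign on the support of $\hat w$, then
\[
[w]_\e^2\ls\Big|\int_I\int\varrho(x\cdot\e)\,\Im(\bar w\,\e\cdot\nabla w)\,dx\,dt\Big|+m^2\|w\|_{L^2_{t,x}}^2 .
\]
\end{lem}

\begin{proof}
We work at a fixed time.

a) The bounded operator $p(D_x+D_y)$ commutes with $K_\e$. Since $|p(\xi)-p(\xi+\eta)|\ls\la\xi\ra^{-1}$ for $|\eta|\le1$, the difference $p(D)w\otimes f-p(D_x+D_y)(w\otimes f)$ has $H^1$ norm $O(m\|w\|_{L^2})$. We apply \eqref{hardy} to it. For $b$, use $K_\e(b\Psi)=bK_\e\Psi+(K_\e b)\,\Psi\circ\sigma_\Pi$ and $|K_\e b|\le2\|\nabla b\|_{L^\infty}$.

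b) Regard $w$ and $f$ as functions of $r=x\cdot\e$ with values in $L^2(\R)$. The reflection interchanges $r$ and $r'=y\cdot\e$, so
\[
\frac1{\sqrt2}K_\e(w\otimes f)=\frac{w(r)-w(r')}{r-r'}\otimes f(r')-w(r')\otimes\frac{f(r)-f(r')}{r-r'} .
\]
Bernstein's inequality gives $\|f(r)-f(r')\|\ls m\min(1,|r-r'|)$. Hence the last term has $L^2$ norm $O(m\|w\|_{L^2})$. For the first term we write
\[
\|w(r)-w(r')\|^2=2\Re\la w(r')-w(r),w(r')\ra-\big(\|w(r')\|^2-\|w(r)\|^2\big)
\]
and use $\pi|D_r|u(r')=\mathrm{p.v.}\int(u(r')-u(r))(r-r')^{-2}dr$. Its squared norm is then
\[
2\pi\Re\int\varrho\,\la|D_r|w,w\ra\,dr-\pi\int(|D_r|\varrho)\,\|w\|^2dr .
\]
Here $|D_r|w=\mp i\partial_rw$ by hypothesis. Also $\||D_r|\varrho\|_{L^\infty}\ls\|\varrho\|_{L^1}\le m^2$, because $\hat\varrho$ is supported in $[-2,2]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:L}]
The operator $L$ is symmetric and of first order, with coefficients in $C_b^\infty$. So the energy method solves $(S-L)w=G$ in $X_\infty$ for smooth data and sources. By density it remains to prove \eqref{Lest} for $w\in X_\infty$.

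Let $h$ solve $Sh=(S-L)w$ with $h(0)=w(0)$. Then $v=w-h$ solves $Sv=Lw$ with $v(0)=0$. Put
\[
R=\|h\|_X+|I|^{1/2}\|w\|_{L^\infty L^2}.
\]
We will show that $\|v\|_X\ls_mR$. For small $|I|$ this implies $\|w\|_X\ls_m\|h\|_X$, which gives \eqref{Lest}.

{\bf Step 1: Sectors.} Let $\delta=c_0m^{-4}$, where $c_0$ is a small absolute constant. Choose a finite partition of unity $1=\sum_{j\ge0}P_j$ by nonnegative Fourier multipliers of order zero. The symbol of $P_0$ is supported in $|\xi|\le2$, and each of the others in a sector of opening $\delta$. Then $v_j=P_jv$ solves
\[
(S-L)v_j=G_j:=LP_jh+(P_jL-LP_j)w,\qquad v_j(0)=0 .
\]
The commutator has order zero, so its norm on $L^2$ is $O_m(1)$. Together with Lemma \ref{l:semi}a), this gives
\[
\|v_j\|_{L^2_{t,x}}+[P_jh]+\|(P_jL-LP_j)w\|_{L^2_{t,x}}\ls_mR .
\]
Hence \eqref{semi} yields, with an absolute constant $C$,
\begin{equation}\label{vj}
\|v_j\|_X\le Cm[v_j]+C_mR .
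\end{equation}
It remains to prove $[v_j]\ls_mR$. For $j=0$ this follows from \eqref{hardy}. Fix $j\ge1$.

{\bf Step 2: Transversal directions.} For real $b\in C_b^\infty(\R^2)$ we have the flux identity
\begin{equation}\label{flux}
\frac d{dt}\int b|v_j|^2=2\int\nabla b\cdot\big(\Im(\bar v_j\nabla v_j)+A^f|v_j|^2\big)+2\Im\la G_j,bv_j\ra .
\end{equation}
If $\|b\|_{W^{1,\infty}}\ls_m1$, then \eqref{semi} and Lemma \ref{l:semi}a) give
\[
\int_I|\la G_j,bv_j\ra|\,dt\ls_mR([v_j]+R).
\]
Taking $b=1$ shows that $\|v_j\|_{L^\infty L^2}^2\ls_mR([v_j]+R)$. Now suppose that $\xi\cdot\e$ has a fixed sign on the $j$th sector, and take $b(x)=\int_{-\infty}^{x\cdot\e}\varrho$. Integrating \eqref{flux} over $I$ and using Lemma \ref{l:semi}b), we obtain
\[
[v_j]_\e^2\ls_mR([v_j]+R).
\]

{\bf Step 3: Grazing directions.} The remaining $\e$ form a set of measure $O(\delta)$. For them \eqref{semi} and \eqref{vj} give $[v_j]_\e^2\le Cm^4[v_j]^2+C_mR^2$. Integrating over all $\e$, we find
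\[
[v_j]^2\le C\delta m^4[v_j]^2+C_mR([v_j]+R),
\]
with $C$ absolute. For small $c_0$ this implies $[v_j]\ls_mR$.
\end{proof}

\section{Conclusion}

Higher regularity will come from the following general observation.

\begin{lem}\label{l:reg}
Let $\cU\subset L^2$ be open and translation invariant. Let $\cF:\cU\to C_b(I;L^2)$ be smooth and commute with spatial translations. Then for each $s\ge0$ the map $\cF$ is locally Lipschitz from $\cU\cap H^s$ to $C_b(I;H^s)$.
\end{lem}

\begin{proof}
Write $s=k+\sigma$ with $k\in\Z$ and $0\le\sigma<1$. Let $\tau_h$ be translation by $h$. If $u\in H^k$, then $h\mapsto\tau_hu$ is $C^k$ into $L^2$. Differentiating $\tau_h\cF(u)=\cF(\tau_hu)$ at $h=0$, we find $\partial^\alpha\cF(u)=\cF_\alpha(U)$ for $|\alpha|\le k$. Here $U=(\partial^\beta u)_{|\beta|\le k}$, and $\cF_\alpha$ is smooth on $\cU\times L^2\times\dots\times L^2$ and commutes with translations. This settles the case $\sigma=0$.

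For $\sigma>0$ let $\delta_h=\tau_h-1$. Near a given point the first two derivatives of $\cF_\alpha$ are bounded. So for $U,U'$ near that point and $|h|\le h_0$ small,
\begin{gather*}
\|\delta_h\cF_\alpha(U)\|\ls\|\delta_hU\|,\\
\|\delta_h(\cF_\alpha(U)-\cF_\alpha(U'))\|\ls\|\delta_h(U-U')\|+\|U-U'\|\,\|\delta_hU'\|,
\end{gather*}
with $L^\infty L^2$ norms on the left and $L^2$ norms on the right. Square these bounds and integrate against $|h|^{-2-2\sigma}dh$ over $|h|\le h_0$. This gives the $H^\sigma$ estimates. Continuity in time follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

{\bf Small data.} On the ball of radius $r\le1$ in $X(\R)$, the map $N:X\to Y$ has Lipschitz constant $O(r^2)$. Proposition \ref{p:X}a) and the contraction principle give a solution with $\|\phi\|_X\ls\|\phi_0\|_{L^2}$. It scatters by Proposition \ref{p:X}c).

{\bf Large data.} By scaling take $\lambda=1$. Put $f=\phi_0-P_{>1}\phi_0$ and $\phi=f+w$. We must solve
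\begin{equation}\label{weq}
(S-L)w=-\Delta f+N(f+w)-Lw,\qquad\|w(0)\|_{L^2}<\eps,
\end{equation}
on an interval $I\subset[-T,T]$ containing $0$. Expand the right side in powers of $w$.

The constant term is $O_m(T)$ in $L^1L^2$. The terms of degree at least two have Lipschitz constant $O_m(r)$ from the ball $\|w\|_X\le r\le1$ to $Y$. We claim that the linear terms have norm $O_m(T^{1/2})$ from $X$ to $Y$. For those coming from $N_5$ and $|\phi|^2\phi$, use \eqref{easy} and Bernstein's inequality for $f$. For $N_3(f,f,w)$, use \eqref{tri} and the bound $[f]\ls m^2T^{1/2}$, which follows from \eqref{hardy}. The only other linear term is
\[
N_3(f,w,f)=-2i\big(a_\ell*(\bar fw)\big)\partial_\ell f-2i\big(a_\ell*(w\,\partial_\ell\bar f)\big)f .
\]
At each time it is $O_m(\|w\|_{L^2})$ in $L^2$, since convolution with $a$ maps $L^{4/3}$ to $L^4$.

By Proposition \ref{p:L} we can choose $r$, and then $\eps<r$ and $T$, depending only on $m$, so that \eqref{weq} is solved by contraction in the ball $\|w\|_X\le r$.

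{\bf Uniqueness and dependence.} If $\phi\in X$ is any solution with the above datum, then $\|\phi-f\|_{X(I)}\to\|w(0)\|_{L^2}<r$ as $I$ shrinks to $\{0\}$. So $\phi$ is the fixed point for short times. Every $L^2$ datum is covered by b). Hence two solutions which agree at one time agree near it, and therefore on their common interval.

Both contractions are polynomial in the unknown and the datum; in b) we keep $f$ fixed and vary $w(0)$. The implicit function theorem gives analyticity. By uniqueness the solution map commutes with translations, so Lemma \ref{l:reg} applies. In particular $H^\infty$ data give smooth solutions, and conservation of $M$ follows by approximation. \qed

\subsection{Proof of Theorem \ref{t:heat}}
We claim that \eqref{theta} defines a bounded polynomial map $\phi\mapsto\theta$ from $X(I_+)$ to $C_b(I_+;L^\infty)$. Granting this, $\phi_0\mapsto e^{-i\theta}\phi$ is analytic and commutes with translations, and Lemma \ref{l:reg} finishes the proof.

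It suffices to estimate the multilinear forms on $X_\infty$. Recall that
\[
A_t=-2a_\ell*\Im(\bar\phi\partial_\ell\phi)-2a_\ell*(A_\ell|\phi|^2).
\]
For the quadratic part we use $e^{\tau\Delta}a=(1-e^{-|x|^2/4\tau})\,a$. The extra factor is radial and bounded by one. Expanding in angular modes about the point $x$ and applying Lemma \ref{l:fejer}, we get, uniformly in $\tau>0$,
\[
\big|e^{\tau\Delta}\big(a_\ell*(\bar u\partial_\ell v)\big)(x)\big|\ls\Big(\int_{\Sp^1}\|K_{\e,x\cdot\e}u\|_{L^2}^2d\e\Big)^{1/2}\Big(\int_{\Sp^1}\|K_{\e,x\cdot\e}v\|_{L^2}^2d\e\Big)^{1/2}.
\]
By \eqref{b1}, the time integral of the right side is $O(\|u\|_X\|v\|_X)$ for every $x$.

For the quartic part we use $\|a*h\|_{L^\infty}\ls\|h\|_{L^{3/2}}^{1/2}\|h\|_{L^3}^{1/2}$ and $\|A_x\|_{L^6}\ls\|\phi\|_{L^3}^2$. These give
\[
\|a_\ell*(A_\ell|\phi|^2)\|_{L^1L^\infty}\ls\|\phi\|_{L^6L^3}^2\|\phi\|_{L^4L^4}\|\phi\|_{L^{12/5}L^{12}}\ls\|\phi\|_X^4,
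\]
and similarly for distinct factors. \qed

\subsection{Proof of Theorem \ref{t:ill}}
Let $\gamma\ne0$ and $\psi_0$ be Schwartz functions with compact Fourier support. Set $u=e^{it\Delta}\gamma$, $\psi=e^{it\Delta}\psi_0$ and
\[
u_\lambda=e^{it\Delta}(e^{i\lambda x_1}\gamma)=e^{i\lambda x_1-i\lambda^2t}u(t,x-2\lambda t\e_1),\qquad\e_1=(1,0).
\]
For small $\eps$, let $\phi$ and $\phi^\lambda$ be the solutions with data $\eps\gamma$ and $\eps(1+e^{i\lambda x_1})\gamma$. As $\lambda\to\infty$, the second datum tends to the first in every $H^s$ with $s<0$.

We have $\phi^\lambda=\eps(u+u_\lambda)+O_X(\eps^3)$ uniformly in $\lambda$, and $\phi=\eps u+O_X(\eps^3)$. Insert these into Duhamel's formula and discard the terms whose Fourier support misses that of $\psi$. For large $\lambda$ and $0<t\le1$ we obtain
\[
\la\phi^\lambda(t)-\phi(t),\psi(t)\ra=-i\eps^3\int_0^t\la Q_\lambda,\psi\ra\,dt'+O(\eps^5),
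\]
where $Q_\lambda=N_3(u,u_\lambda,u_\lambda)+N_3(u_\lambda,u,u_\lambda)-2g|u_\lambda|^2u$.

The product $\bar u_\lambda u$ has frequencies of size $\lambda$, so convolution with $a$ gains a factor $\lambda^{-1}$. Thus the last two terms of $Q_\lambda$ are bounded in $L^2$ by $C\||u_\lambda|(|u|+|\nabla u|)\|_{L^2}$. This is bounded and tends to zero at each positive time. The first term equals $-2\lambda(a_1*|u_\lambda|^2)u$, plus products of $u$ or $\nabla u$ with bounded decaying functions translated by $2\lambda t'\e_1$. These products also contribute $o(1)$. Substituting $r=2\lambda t'$, we find
\[
\int_0^t\la Q_\lambda,\psi\ra\,dt'=-\int_0^{2\lambda t}\!\!\iint a_1(x-y-r\e_1)\,|u|^2\big(\tfrac r{2\lambda},y\big)\,(u\bar\psi)\big(\tfrac r{2\lambda},x\big)\,dx\,dy\,dr+o(1).
\]
Since $\int_0^\infty|a_1(x-r\e_1)|\,dr\le\frac14$, dominated convergence shows that the limit is $-\la\Theta\gamma,\psi_0\ra$, where
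\[
\Theta(x)=\int_0^\infty(a_1*|\gamma|^2)(x-r\e_1)\,dr .
\]
Now $\Theta\not\equiv0$, because $\Delta\partial_1\Theta=\frac12\partial_2|\gamma|^2$. The analytic function $\gamma$ is nonzero almost everywhere. So we can choose $\psi_0$ with $\la\Theta\gamma,\psi_0\ra\ne0$. For all small $\eps$ it follows that $\liminf_{\lambda\to\infty}|\la\phi^\lambda(t)-\phi(t),\psi(t)\ra|\gtrsim\eps^3$. The functions $\phi^\lambda(t)$ are bounded in $L^2$, so this also rules out convergence to $\phi(t)$ in distributions. \qed

\subsection{Proof of Theorem \ref{t:dense}}
We use the pseudoconformal transformation in the classical way, as in \cite{CW}. Scattering for large weighted data with $g<0$ was announced in \cite{Lim}.

We first recall why smooth solutions are global. By the Bogomolny identity
\[
\int|D_x\phi|^2-\frac12|\phi|^4\,dx=\int|(D_1+iD_2)\phi|^2dx\ge0,
\]
the energy bounds $\|D_x\phi\|_{L^2}$ and $\|\phi\|_{L^4}$ when $g<1$. Since $\|A_x\|_{L^4}\ls\|\phi\|_{L^2}\|\phi\|_{L^4}$, the $H^1$ norm stays bounded, and Theorem \ref{t:main}b) can be iterated.

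Let $\mathcal O\subset L^2$ be the set of data whose solutions exist on $[-1,1]$. It contains $H^\infty$. The trajectory of such a solution is compact in $L^2$, so it lies in a single set $\cU$ from Theorem \ref{t:main}b). Finitely many applications of that theorem show that $\mathcal O$ is open, and that the flow $\mathcal O\to C([-1,1];L^2)$ is continuous.

Let $\psi$ be the solution with datum $\psi_0\in\mathcal O$. For $t\ge0$ define
\[
\phi(t)=\mathcal C_t\,\psi\Big(\frac t{1+t}\Big),\qquad\mathcal C_tu(x)=\frac1{1+t}\,e^{\frac{i|x|^2}{4(1+t)}}\,u\Big(\frac x{1+t}\Big).
\]
The operators $\mathcal C_t$ are unitary. With $\tau=t/(1+t)$ they satisfy $\mathcal C_te^{i\tau\Delta}=e^{it\Delta}\mathcal C_0$. Hence $e^{-it\Delta}\phi(t)\to\mathcal C_0e^{-i\Delta}\psi(1)$ as $t\to\infty$. We claim that $\phi$ is the solution of \eqref{NLS} with datum $e^{i|x|^2/4}\psi_0$.

If $\psi_0$ is Schwartz, then $\psi$ stays Schwartz by the usual weighted energy estimates, since $A$ is bounded with all its spatial derivatives. The function $|x|^2+|y|^2$ does not depend on $\vartheta$, so \eqref{form} and \eqref{series} give $N(e^{i\beta|x|^2}u)=e^{i\beta|x|^2}N(u)$ for real $\beta$. Together with scaling, this yields
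\[
S\phi=(1+t)^{-2}\mathcal C_t(S\psi)(\tau)=(1+t)^{-2}\mathcal C_tN(\psi(\tau))=N(\phi).
\]
For general $\psi_0\in\mathcal O$, approximate by Schwartz data. The corresponding smooth solutions converge to $\phi$ in $C_b([0,\infty);L^2)$. By continuous dependence, $\phi$ agrees with the maximal forward solution on its lifespan. That lifespan is infinite, since $\phi([0,t_1])$ is compact in $L^2$ for every finite $t_1$.

So all data in $e^{i|x|^2/4}\mathcal O$ give solutions which exist and scatter forward in time. The same argument, with $1-t$ in place of $1+t$ and the opposite phase, treats $e^{-i|x|^2/4}\mathcal O$ for $t\le0$. The intersection of these two open sets contains the Schwartz class. \qed

\end{document}
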